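\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dens}{dens}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Groups with negative branched immersions are virtually special}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the fundamental group of a compact 2-complex with negative branched immersions -- for instance, one of negative sectional curvature -- is virtually special and virtually free-by-cyclic. No hierarchy, cubulation or finite quotient is assumed.
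\end{abstract}

\section{Introduction}

\begin{definition}\label{defn: NBI}
A map $Y\to X$ of combinatorial 2-complexes is a \emph{branched immersion} if it is combinatorial on 1-skeleta, is modelled on some $z\mapsto z^d$ ($d\geq1$) on each 2-cell, and is injective on links of vertices. The sum of the degrees $d$ is $\Area(Y)$. A vertex is \emph{regular} if its link is non-empty and has no vertex of valence less than two. A compact 2-complex $X$ has \emph{negative branched immersions} if
\[
\chi(Y^{(1)})+\Area(Y)<0
\]
for every branched immersion $Y\to X$ such that $Y$ is compact and non-empty and all of its vertices are regular.
\end{definition}

An inequality of this kind drives the proofs, by Louder--Wilton \cite{LW20} and Wise \cite{Wis22}, that one-relator groups with torsion are coherent. Those groups have much stronger properties. They are virtually special \cite{Wis21}, hence linear and residually finite, and they are virtually free-by-cyclic \cite{KL24}. These facts are proved using the Magnus hierarchy, which has no evident counterpart when there are several relators. We show that they follow from the inequality alone.

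\begin{theorem}\label{thm: main}
Let $X$ be a compact, connected 2-complex with negative branched immersions. Then $\pi_1X$ is a locally quasiconvex hyperbolic group, is virtually compact special, and is virtually free-by-cyclic. In particular, it is linear over $\Z$ and all of its finitely generated subgroups are separable.
\end{theorem}

The free kernel may have infinite rank. By the combinatorial Gauss--Bonnet formula, the hypothesis holds whenever $X$ has negative sectional curvature in the sense of Wise \cite{Wis04}.

\begin{corollary}
The fundamental group of a compact, connected, angled 2-complex of negative sectional curvature is virtually compact special and virtually free-by-cyclic.
\end{corollary}

Wise proved coherence and local quasiconvexity theorems for such complexes in \cite{Wis04}. As far as we know, even the residual finiteness of their fundamental groups was open.

The closest earlier results are the following. Linton proved that one-relator groups with negative immersions are hyperbolic and virtually special \cite{Lin}, and a recent preprint extends virtual specialness to all hyperbolic one-relator groups \cite{OAI26}. Linton also showed, in the appendix to \cite{FLS26}, that \emph{cubulated} locally quasiconvex hyperbolic groups are virtually free-by-cyclic, which settles problems of Abdenbi--Wise and Wise in that case. The main content of Theorem \ref{thm: main} is that the cubulation exists. Section \ref{sec: stackings} explains what this gives, and what it leaves open, for the conjecture on stackings that ends \cite{LW20}.

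Here is the plan of the proof. By counting vertices, we see that $G=\pi_1X$ is locally indicable, hyperbolic and locally quasiconvex. Local indicability embeds $\Q G$ in a division ring $D$, and our substitute for the Magnus hierarchy is Hughes's induction on the complexity of elements of $D$ \cite{Hug70}. We use it three times. The first application shows that $b_2^{(2)}(G)=0$, and the second that $D$ is a universal localization of $\Q G$. The third shows that a subgroup acting affinely on $D/\Q G$ is virtually special if its point stabilizers are. It rests on a theorem of Groves--Manning \cite{GM23}, and so on the work of Agol \cite{Ago13} and Wise \cite{Wis21}. The theorem then follows by considering the free affine action of $G$ on the elements of $\Q G$ of augmentation one.

\section{Counting vertices}\label{sec: counting}

Until Section \ref{sec: stackings}, $X$ is as in Theorem \ref{thm: main} and $G=\pi_1X$. Attaching maps of 2-cells are assumed to be immersions. A vertex that is not regular is \emph{singular}.

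Suppose that $Y$ is immersed in $X$. For a vertex $v$ of $Y$, put
\[
\kappa_0(v)=1-\tfrac12\,\mathrm{valence}(v)+\sum_{c}1/\ell(c),
\]
where $c$ ranges over the corners at $v$ and $\ell(c)$ is the perimeter of the corresponding 2-cell of $X$. The \emph{type} of an oriented edge $e$ of $Y$ consists of its image in $X$ and the set of sides of 2-cells along that image which lift along $e$. The use of linear programming in the next lemma follows \cite{LW24,Wil24}.

\begin{lemma}\label{lem: curvature}
There are constants $\epsilon,C>0$ and a real function $\psi$ on types, which changes sign when the edge is reversed, with the following property. The quantity
\[
\kappa(v)=\kappa_0(v)+\sum_{e\text{ leaving }v}\psi(e)
\]
is at most $-\epsilon$ if $v$ is regular, and at most $C-\epsilon$ if $v$ is singular. Consequently, every compact $Y$ immersed in $X$ satisfies
\begin{equation}\label{eq: count}
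\epsilon\,|Y^{(0)}|\leq C\,|\Sing Y|-\chi(Y).
\end{equation}
\end{lemma}
\begin{proof}
The link of a regular vertex is one of finitely many subgraphs of links of $X$. Give these subgraphs non-negative integer multiplicities, not all zero, so that each type occurs as often as its reverse. Pairing half-edges produces a graph immersed in $X^{(1)}$, along which the corners join up into circles that cover attaching maps of $X$. Filling these circles gives a branched immersion $Y\to X$ with all vertices regular, and $\sum\kappa_0=\chi(Y^{(1)})+\Area(Y)<0$.

The equations are rational, so $\sum\kappa_0$ is negative on every non-zero, non-negative real solution. Farkas' lemma now provides $\psi$ and $\epsilon$. The constant $C$ exists because there are finitely many links. Finally, $\sum_v\kappa(v)=\chi(Y)$ for compact immersed $Y$.
\end{proof}

Let $Y$ be compact and connected, and let $Y_2$ be the union of its closed 2-cells. Crushing the components of $Y_2$ leaves a connected graph, so
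\begin{equation}\label{eq: two part}
\chi(Y)\leq\chi(Y_2)\quad\text{if }Y_2\neq\varnothing.
\end{equation}
After collapsing free faces, we deduce that a compact, connected complex immersed in $X$ either is contractible or has $\chi\leq0$. By Wise's results on non-positive immersions \cite{Wis22}, $X$ is aspherical and $G$ is locally indicable.

Let $\Theta\to X^{(1)}$ be a combinatorial map of graphs. Attach reduced van Kampen diagrams to some loops of $\Theta$ that are null-homotopic in $X$, and fold the result to an immersion $Y\to X$, as in \cite[\S4]{LW20}. We call $Y$ a \emph{filling} of $\Theta$. The map $\Theta\to Y$ is bijective on components and $\pi_1$-surjective on each of them. Since the diagrams are reduced, each edge outside the image of $\Theta$ has at least two sides. So all singular vertices lie in that image.

\begin{lemma}\label{lem: fillings}
The number of cells in a filling of a finite connected graph $\Theta$ is bounded by a linear function of the size of $\Theta$. Some filling of $\Theta$ is $\pi_1$-injective in $X$.
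\end{lemma}
\begin{proof}
We have $\chi(Y)\geq1-b_1(\Theta)$, so the bound follows from (\ref{eq: count}). Attaching diagrams to all null-homotopic loops, one at a time, gives fillings $Y_1\to Y_2\to\cdots$. Infinitely many of the maps $\Theta\to Y_i$ are isomorphic over $X$. A map over $X$ between connected immersed complexes is determined by the image of one vertex, so the maps between these $Y_i$ are isomorphisms. Any one of them is as required.
\end{proof}

\begin{theorem}\label{thm: lqc}
The group $G$ is hyperbolic and locally quasiconvex.
\end{theorem}
\begin{proof}
A null-homotopic loop of length $n$ has a simply connected filling with $O(n)$ cells. So $\wt X$ satisfies a linear homological isoperimetric inequality with coefficients in $\Z/2$, and this implies hyperbolicity \cite{KK21}.

Let $H\leq G$ be finitely generated, and represent it by a finite, connected, based graph $\Theta$. Below, `bounded' means bounded in terms of $X$ and $\Theta$. Let $\gamma$ be a shortest based loop in $X^{(1)}$ representing some $h\in H$, and let $n$ be its length. Choose a filling $Y$ of $\Theta\vee\gamma$ such that $\pi_1\Theta\to\pi_1Y$ is onto. It has $O(n)$ cells. We use the same names for $\Theta$, $\gamma$ and their images, and write $d$ for the distance to the base point in $Y^{(1)}$. We claim that a middle vertex $m$ of $\gamma$ has $d(m)\leq n/3$ when $n$ is large.

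Suppose not, and let $\ell$ bound the perimeters of the 2-cells. Choose an integer $R\in[n/9,2n/9]$ such that boundedly many vertices satisfy $R\leq d\leq R+\ell$. Let $Y^-$ be the union of the closed cells that have a vertex with $d<R$, and let $Y^+$ be the union of the other closed cells. Then $Y^-$ is connected and contains $\Theta$, and $I=Y^-\cap Y^+$ is a graph of bounded size. Each component of $Y^+$ meets $I$ and has $\chi\leq1$. As $\chi(Y)\geq1-b_1(\Theta)$, it follows that $\chi(Y^-)$ is bounded below.

Collapse free faces of $Y^-$ outside $I\cup\Theta$ for as long as possible, and call the result $Z$. Then $Y'=Z\cup Y^+$ is a deformation retract of $Y$. By (\ref{eq: count}) and (\ref{eq: two part}), the complex $W=Z_2\cup I\cup\Theta$ has bounded size. An edge of $Z$ outside $W$ lies in no 2-cell of $Y'$. Since $\pi_1\Theta\to\pi_1Y'$ is onto, every such edge separates $Y'$, and every component of $W\cup Y^+$ that misses $\Theta$ is simply connected.

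Let $\gamma'$ be the maximal subpath of $\gamma$ around $m$ on which $d\geq R$. It has length at least $2n/9$, its endpoints lie in $I$, and it is contained in a component $U$ of $W\cup Y^+$. For large $n$, $U$ misses $\Theta$, because $W$ is bounded. An embedded path in $Z$ joining the endpoints of $\gamma'$ cannot leave $U$, so it lies in $W$. Hence $\gamma'$ is homotopic to a path of bounded length. This contradicts the choice of $\gamma$ and proves the claim.

Thus, for large $n$, $h$ is a product of two elements of $H$ of length at most $5n/6+1$. So $H$ is at most polynomially distorted. A subexponentially distorted subgroup of a hyperbolic group is quasiconvex \cite[Proposition 2.6]{Kap01}.
\end{proof}

\section{The division ring}\label{sec: ring}

Modules are left modules unless stated otherwise, and unadorned tensor products are over $\Q$. Since $G$ is locally indicable, $\Q G$ embeds in its Hughes-free division ring $D$, and $b_i^{(2)}(G)=\dim_DH_i(G;D)$ \cite{JLA20}. For $L\leq G$, let $D_L\subseteq D$ be the division ring generated by $\Q L$. We use the following facts; see \cite{Gra20,JLA20} and the summary in \cite[\S2]{JL25}.

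\begin{enumerate}[(D1)]
\item For $H\leq L$, the multiplication map $D_H\otimes_{\Q H}\Q L\to D_L$ is injective.
\item Let $L$ be finitely generated, let $\phi\colon L\to\Z$ be onto with kernel $K$, and let $\phi(t)=1$. Then $D_L$ is the Ore division ring of the skew Laurent polynomial ring $D_K[t^{\pm1}]$. So it embeds in $D_K((t))$ and in $D_K((t^{-1}))$.
\item Fix a Conradian left order on $L$. For $k=\Q$ or $\mathbb C$, let $k((L))$ be the space of formal series with well-ordered support. The action of $\Q L$ on $k((L))$ extends to $D_L$.
\end{enumerate}

The letters $K$ and $t$ will always be related to $\phi$ as in (D2). Diagonal actions were used in a similar way to the next lemma by Jaikin-Zapirain and Linton \cite{JL25}.

\begin{lemma}\label{lem: absorption}
Let $M$ be a countable $\Q L$-module and $V$ a $D_L$-module. Then $M\otimes V$, with the diagonal action of $L$, embeds in a $D_L$-module. The same holds for right modules.
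\end{lemma}
\begin{proof}
We may take $V=D_L$, which embeds in $\Q((L))$ by (D3). Choose a $\Q$-linear injection $\iota\colon M\to\mathbb C$. Then
\[
m\otimes\sum a_hh\longmapsto\sum a_h\,\iota(h^{-1}m)\,h
\]
is an equivariant injection $M\otimes\Q((L))\to\mathbb C((L))$.
\end{proof}

We next set up a version of Hughes's induction; compare \cite{Hug70,DHS04,JLA20}. An \emph{expression} over $L$ is a finite formal sum of terms. A \emph{term} is a formal product
\[
\tau=\lambda\, g_0E_1^{-1}g_1\cdots E_r^{-1}g_r\qquad(r\geq0),
\]
where $\lambda\in\Q$, $g_i\in L$, and the $E_i$ are previously constructed expressions with non-zero value in $D$. Every element of $D_L$ is the value of an expression over $L$. Using natural sums of ordinals, define \emph{complexities} by
\[
\|\tau\|=\omega^{\|E_1\|}\oplus\cdots\oplus\omega^{\|E_r\|},\qquad \|E\|=\bigoplus_{\tau\text{ a term of }E}\omega^{\|\tau\|}.
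\]
An expression that is inverted anywhere inside $E$ has smaller complexity than $E$.

Given $\phi\colon L\to\Z$, the term $\tau$ is \emph{homogeneous} if every $E_i$ is, and its degree is then $\sum\phi(g_i)-\sum\deg E_i$. An expression is \emph{homogeneous} if its terms are homogeneous and share a degree.

\begin{lemma}\label{lem: Hughes}
\begin{enumerate}[(i)]
\item An expression $E$ over $L$ can be rewritten as $E'g$, where $g\in L$, $\|E'\|=\|E\|$, and $E'$ is an expression over a finitely generated subgroup $H\leq L$ which is not homogeneous for any non-zero $\phi\colon H\to\Z$. We call $H$ the \emph{source}.
\item In the situation of (D2), a term $\tau$ over $L$ expands in $D_K((t))$ as a sum of elements $\tau't^j$, where the $\tau'$ are terms over $K$ and each $j$ occurs finitely often. If $\tau$ is homogeneous, there is one summand and $\|\tau'\|=\|\tau\|$. Otherwise $\|\tau'\|<\|\tau\|$ for every summand.
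\item In the same situation, if $E$ is not homogeneous then each coefficient of its expansion is an expression over $K$ of complexity less than $\|E\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw $E$ as a connected graph with an initial and a terminal vertex and with edges labelled by group elements. Products are series connections, sums are parallel connections, and inversion exchanges the two distinguished vertices. At any vertex other than the initial one, we may multiply the incoming labels on the right by $g$ and the outgoing labels on the left by $g^{-1}$. This multiplies the value by $g$ if the vertex is terminal, and otherwise does not change it. Use such moves to make the labels on a spanning tree trivial, and let $H$ be generated by the labels. In a homogeneous expression, the $\phi$-values of the labels form a coboundary. A coboundary that vanishes on a spanning tree is zero, which proves (i).

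We prove (ii) and (iii) together, by induction on complexity. Part (iii) for $E$ follows from part (ii) for its terms: each term $\tau$ contributes at most $\omega^{\|\tau\|}$ to the complexity of a given coefficient, and some term contributes less.

For (ii), consider a factor $E_i^{-1}$. If $E_i$ is homogeneous, it is an expression over $K$ of the same complexity, times a power of $t$. Otherwise, discard the initial coefficients of $E_i$ that vanish in $D$, and invert by the geometric series. By (iii), only expressions of complexity less than $\|E_i\|$ are inverted in the resulting terms. So these terms have complexity less than $\omega^{\|E_i\|}$. Now multiply out.
\end{proof}

The expansion of $E$ is a formal computation, except that certain coefficients are discarded or inverted. All of these have complexity less than $\|E\|$.

We also need the usual linearization \cite[Chapter 7]{Coh06}. For each expression $E$ over $L$, there are a square matrix $A$, a row $u$ and a column $v$ over $\Q L$ with the following property. In any $\Q L$-algebra in which $E$ can be evaluated, $A$ is invertible and $E=uA^{-1}v$.

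\section{The second $L^2$-Betti number}

Let $C_*$ be the rational cellular chain complex of $\wt X$. A set $B$ of edges \emph{fills} a 2-cell $\sigma$ if $\sigma$ is in the support of a chain in $C_2$ whose boundary is supported in $B$. If $B$ is random and its law is invariant under $H\leq G$, put
\[
\dens_HB=\sum_e\mathbb P(e\in B),
\]
where $e$ runs over representatives of the $H$-orbits of edges. We show that a sparse set fills few cells, whereas a non-zero cycle over $D$ can be filled by very sparse sets.

\begin{lemma}\label{lem: sparse}
There is a constant $C'$ such that a $G$-invariant random set $B$ fills any given 2-cell with probability at most $C'\dens_GB$.
\end{lemma}
\begin{proof}
Choose reduced diagrams for the based loops of $\wt X$, equivariantly. Regard $B$ as a graph, and let $Y\to\wt X$ be the filling that uses the diagrams of all loops in $B$ of length at most $R$. It depends equivariantly on $B$, and for fixed $R$ it has uniformly finite fibres. Let $n_i$ be the expected number of $i$-cells of $Y$ above a set of orbit representatives, and let $b=\dens_GB$. By invariance, the contributions of $\psi$ cancel in expectation, and Lemma \ref{lem: curvature} gives
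\[
\epsilon n_0\leq 2Cb-(n_0-n_1+n_2).
\]

A square-summable 1-cocycle on $Y$ that vanishes on $B$ is the coboundary of a function that vanishes on $B$, by $\pi_1$-surjectivity. This function is square-summable, since every vertex is within bounded distance of $B$. Additivity of von Neumann dimension for equivariant random Hilbert spaces \cite{Gab02} therefore gives $n_1\leq n_0+n_2+b$. Hence $\epsilon n_0\leq(2C+1)b$.

The probability that $\sigma$ lies in the image of $Y$ is at most $n_0$. Since $H_2(\wt X)=0$, a cell filled by $B$ lies in that image for all large $R$.
\end{proof}

The \emph{support} of an element of $D_H\otimes_{\Q H}C_i$ is the union of the $H$-orbits of cells whose coefficient is non-zero.

\begin{lemma}\label{lem: filling cycles}
Let $H\leq G$ and $c\in D_H\otimes_{\Q H}C_2$. Let $\Theta$ be an $H$-invariant set of edges containing the support of $\partial c$, and let $\sigma$ be in the support of $c$. For each $\eta>0$ there is an $H$-invariant random set $B$, with $\dens_HB<\eta$, such that $\Theta\cup B$ fills $\sigma$ with probability greater than $1-\eta$.
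\end{lemma}
\begin{proof}
Write $c=\sum\tau_i\otimes\sigma_i$, for terms $\tau_i$ and cells $\sigma_i$. We argue by induction on $\|\sum\tau_i\|$, for all $H$ at once. We are free to replace $\sigma$ by an $H$-translate.

Apply Lemma \ref{lem: Hughes}(i) to each $\tau_i$, absorb the group element into $\sigma_i$, and let $H_0$ be generated by the sources. Then $c$ comes from a chain over $H_0$, which satisfies the hypotheses for some $H$-translate of $\sigma$, by (D1). If $B_0$ solves the problem for $H_0$, take independent copies $B_0^h$ indexed by a left transversal of $H_0$ in $H$. Then $\bigcup hB_0^h$ solves it for $H$. So we may assume that $H=H_0$.

If $H$ is trivial, then $c$ is a finite chain and we take $B=\varnothing$. Otherwise choose $\phi\colon H\twoheadrightarrow\Z$. Some $\tau_i$ is not homogeneous. Expand each $\tau_i$ and keep only the powers $t^j$ with $j\leq n$. Absorbing these powers into the cells gives a chain $c_n\in D_K\otimes_{\Q K}C_2$ of smaller complexity.

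After translating $\sigma$, we may assume that it is in the support of $c_n$ for all $n\geq n_0$. Outside $\Theta$, the boundary of $c_n$ cancels against that of the discarded tail. So $\partial c_n$ is supported in $\Theta\cup t^nB_*$, where $B_*$ is a finite union of $K$-orbits that does not depend on $n$.

Fix a large integer $N$. By induction, for $n_0\leq n<n_0+N$ there are $K$-invariant random sets $B_n$ with $\dens_KB_n<1/N$, such that $\Theta\cup t^nB_*\cup B_n$ fills $\sigma$ with probability greater than $1-\eta$. Choose them independently, and put $B'=B_*\cup\bigcup t^{-n}B_n$. Now let
\[
B=\bigcup_{i\in\Z}t^{iN+s}B'_i,
\]
where the $B'_i$ are independent copies of $B'$, and $s$ is independent of them and uniform in $\{0,\ldots,N-1\}$. The law of $B$ is $H$-invariant, and $\dens_HB\leq(\dens_KB_*+1)/N$. Exactly one $n=iN+s$ lies in $[n_0,n_0+N)$, and $B$ contains a copy of $t^nB_*\cup B_n$ for that $n$. So $B$ is as required when $N$ is large.
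\end{proof}

Apply the two lemmas to a cycle, with $H=G$ and $\Theta=\varnothing$.

\begin{corollary}\label{cor: b2}
$H_2(G;D)=0$.
\end{corollary}

\section{Torsion modules}\label{sec: torsion}

Let $L\leq G$ and let $N$ be a $\Q L$-module. Its \emph{rank} $\rk N$ is the dimension of $D_L\otimes_{\Q L}N$. We call $N$ \emph{torsion} if $\rk N=0$, \emph{independent} if $\Tor_1^{\Q L}(D_L,N)=0$, and \emph{acyclic} if it is both. These notions are unaffected by inducing to a larger subgroup.

A square matrix $A$ over $\Q L$ is \emph{non-singular} if it is invertible over $D$. In that case $\coker A=\Q L^n/\Q L^nA$ is acyclic. Every finitely generated torsion module is a quotient of such a cokernel.

\begin{lemma}\label{lem: Tor2}
\begin{enumerate}[(i)]
\item $\Tor_2^{\Q L}(D_L,N)=0$ for every $N$. Hence submodules of independent modules are independent, and the kernel, image and cokernel of a map of acyclic modules are acyclic.
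\item If $N$ is independent and has projective dimension at most one, then its finitely generated submodules are finitely presented.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) we may induce up to $G$ and assume that $N$ is countable. Use the free resolution $C_*\otimes N$. The group in question is the kernel of $\partial_2$ on $(D\otimes N)\otimes_{\Q G}C_2$. By Corollary \ref{cor: b2}, $\partial_2$ is injective with coefficients in any right $D$-module. So the kernel vanishes by Lemma \ref{lem: absorption}. The remaining assertions follow from long exact sequences.

Part (ii) is an argument from \cite{JL25}. Let $U=F/P$ be a submodule, with $F$ free of finite rank. Since $\Q L$ has global dimension at most two, $P$ is projective, and by (i) it has finite rank. Write $P$ as a summand of a free module $F'$. Some finitely generated free summand $F''$ of $F'$ contains elements of $P$ that span $D_L\otimes_{\Q L}P$. The map $P\to F'/F''$ vanishes over $D_L$, hence vanishes. So $P$ is a summand of $F''$.
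\end{proof}

Let $\Lambda_L$ be the universal localization of $\Q L$ at the non-singular matrices. It is a local ring with residue ring $D_L$ \cite[Chapter 7]{Coh06}. So expressions over $L$ can be evaluated in $\Lambda_L$, and by Gaussian elimination every element is such a value.

\begin{lemma}\label{lem: kernel}
Each element of the kernel of $N\to\Lambda_L\otimes_{\Q L}N$ lies in a finitely generated torsion submodule of $N$.
\end{lemma}
\begin{proof}
Let $T(N)$ be the union of these submodules. If $A$ is non-singular and $x$ is a column over $N$ such that $Ax$ has entries in $T(N)$, then $x$ has entries in $T(N)$. So $T(N/T(N))=0$, and it suffices to embed each module $N$ with $T(N)=0$ in a $\Lambda_L$-module.

Given a non-singular $A$ and a column $b$ over $N$, freely adjoin a solution of $Ax=b$. This gives an extension $0\to N\to N'\to\coker A\to0$. Let $Z\subseteq N'$ be finitely generated and torsion. By Lemma \ref{lem: Tor2}, its image in $\coker A$ is finitely presented and independent. So $Z\cap N$ is finitely generated and torsion, hence zero. Thus $N$ embeds in $N'/T(N')$.

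Iterating, we embed $N$ in a module $N''$ in which all such equations have solutions, and with $T(N'')=0$. The last condition makes the solutions unique, so $N''$ is a $\Lambda_L$-module.
\end{proof}

Suppose we are in the situation of (D2), and $N$ has a given finite presentation over $\Q L$. For $I\subseteq\Z$, let $N_I$ be the $\Q K$-submodule generated by the $t^ix$, where $i\in I$ and $x$ is a generator. If $w$ bounds the spread of $\phi$ on each relation, then
\begin{equation}\label{eq: window}
N_{\geq a}\cap N_{\leq b}\subseteq N_{[a,b+w]}\qquad(a\leq b+1).
\end{equation}
Indeed, the two representatives of an element of the intersection differ by a combination of translates of relations. Subtract from the first representative those translates that lie wholly in degrees greater than $b$.

\begin{theorem}\label{thm: localization}
For every $L\leq G$ we have $\Lambda_L=D_L$.
\end{theorem}
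\begin{proof}
We show that an expression $E$ that vanishes in $D$ also vanishes in $\Lambda_L$, by induction on $\|E\|$ for all $L$ at once. By Lemma \ref{lem: Hughes}(i), we may assume that $L$ is the source and is non-trivial. Choose $\phi\colon L\twoheadrightarrow\Z$. By the inductive hypothesis, the expansion of $E$ is valid in $\Lambda_K((t))$, and all its coefficients vanish there.

Linearize $E$ as $uA^{-1}v$. Let $N$ be the $\Q L$-module generated by a column $x$ and an element $y$, with relations $Ax=vy$, and put $e=ux$. Then $\Lambda_L\otimes_{\Q L}N$ is free on $y$, and $e=Ey$ there. Finitely generated torsion modules are killed by tensoring with $\Lambda_L$. So it suffices to find such a submodule of $N$ that contains $e$.

Let $\rho(m)$ be the least rank of a finitely generated $\Q K$-submodule of $N$ containing $e,te,\ldots,t^me$. We claim that $\rho$ is bounded. Over $\Lambda_K((t))$ we have
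\[
(u,0)=uA^{-1}\cdot(A,-v).
\]
Truncating the series $uA^{-1}$ shows that each $t^ie$ dies in $\Lambda_K\otimes_{\Q K}(N/N_{\geq j})$, for every $j$. Take $j$ so large that $e,\ldots,t^me\in N_{<j}$. By Lemma \ref{lem: kernel}, their images in $N/N_{\geq j}$ lie in a finitely generated torsion submodule $Z$. Lift generators of $Z$ to $N_{<j}$, and let $M$ be generated by these lifts and $N_{[j,j+w]}$. By (\ref{eq: window}), $M$ contains $e,\ldots,t^me$, and $M/N_{[j,j+w]}$ is a quotient of $Z$. So $\rk M\leq\rk N_{[0,w]}$, which proves the claim.

The function $\rho$ is non-decreasing, so it has a constant value $r$ for $m\geq m_0$. Choose a finitely generated $\Q K$-submodule $M$ of rank $r$ containing $e,\ldots,t^{m_0+1}e$, and put $M_n=M+tM+\cdots+t^nM$.

The rows of $(A,-v)$ are linearly independent over $D_K[t^{\pm1}]$. So, over $\Q K$, the module $N$ is independent and has projective dimension at most one. By Lemma \ref{lem: Tor2}, $M_n\cap t^{n+1}M$ is finitely generated and
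\[
\rk M_{n+1}=\rk M_n+r-\rk(M_n\cap t^{n+1}M).
\]
The intersection contains $t^{n+1}e,\ldots,t^{n+1+m_0}e$, so its rank is at least $r$. Hence $\rk M_n\leq r$ for all $n$. It follows that $D_K\otimes_{\Q K}(\Q L\cdot M)$ is finite-dimensional over $D_K$, and is therefore a torsion $D_K[t^{\pm1}]$-module. By (D2), $\Q L\cdot M$ is a finitely generated torsion $\Q L$-module, and it contains $e$.
\end{proof}

A universal localization $R\to\Lambda$ satisfies $\Lambda\otimes_R\Lambda=\Lambda$ and $\Tor_1^R(\Lambda,\Lambda)=0$ \cite[Chapter 4]{Sch85}. Together with Lemma \ref{lem: kernel}, this gives the following.

\begin{corollary}\label{cor: localization}
The module $D_L/\Q L$ is acyclic. An element of a module $N$ that dies in $D_L\otimes_{\Q L}N$ lies in a finitely generated torsion submodule.
\end{corollary}

\section{Closures}\label{sec: closures}

Let $H\leq L\leq G$, and let $\Q[L/H]_0$ be the kernel of the augmentation on $\Q[L/H]$. Put
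\[
V=D_L\otimes_{\Q L}\Q[L/H]_0,\qquad p(gH)=1\otimes(gH-H)\in V.
\]
Then $p(gg'H)=g\,p(g'H)+p(gH)$. So $\cl_L(H)=\{g\in L: p(gH)=0\}$ is a subgroup, and the fibres of $p$ correspond to its cosets. We say that $H$ is \emph{dense} in $L$ if $\cl_L(H)=L$, that is, if $V=0$. Closures of this kind were studied in free groups by Jaikin-Zapirain \cite{Jai24}.

\begin{lemma}\label{lem: induced}
Let $M$ be a countable $\Q H$-module and let $S=\cl_L(H)$. Every torsion submodule $Z$ of $N=\Ind_H^LM$ is induced from a submodule of $\Ind_H^SM$.
\end{lemma}
\begin{proof}
Define a $\Q$-linear map $\nabla\colon N\to N\otimes V$ by $\nabla x=x\otimes p(gH)$ for $x\in gM$. For all $g\in L$ and $x\in N$,
\[
\nabla(gx)=g\nabla x+gx\otimes p(gH).
\]
So $\nabla$ induces a $\Q L$-linear map $Z\to(N/Z)\otimes V$. Since $Z$ is torsion, this map vanishes by Lemma \ref{lem: absorption}.

Thus, for each $\Q$-linear $\lambda\colon V\to\Q$, the operator that multiplies $gM$ by $\lambda(p(gH))$ preserves $Z$. Some $\lambda$ separates any given finite subset of $V$. Applying polynomials in these operators, we see that $Z$ contains the components of its elements along the fibres of $p$.
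\end{proof}

\begin{lemma}\label{lem: finitely many}
A finitely generated subgroup $H$ is dense in only finitely many finitely generated subgroups of $G$.
\end{lemma}
\begin{proof}
Represent $H$ by a finite, connected, based graph $\Theta$, and suppose that $H$ is dense in a finitely generated group $L$. By Lemma \ref{lem: fillings}, $\Theta\to X$ factors through a based immersion $Y\to X$, with $Y$ compact and connected, which maps $\pi_1Y$ isomorphically to $L$. Choose $Y$ with as few cells as possible. Then it has no free face outside the image of $\Theta$.

Suppose that an edge outside this image lies in no 2-cell. By minimality, it defines a non-trivial free splitting of $L$ in which $H$ is elliptic. Sending $gH-g'H$ to the path between the corresponding vertices of the Bass--Serre tree gives a non-zero map from $\Q[L/H]_0$ to a free module. This contradicts density.

So all singular vertices lie in the image of $\Theta$. Density also implies that $H_1(H;D)\to H_1(L;D)$ is onto, whence $\chi(Y)\geq-b_1(\Theta)$. By (\ref{eq: count}), there are finitely many possibilities for $Y$.
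\end{proof}

\begin{lemma}\label{lem: closure}
If $H$ is finitely generated and $H\leq L\leq G$, then $\cl_L(H)$ is finitely generated and $H$ is dense in it.
\end{lemma}
\begin{proof}
Let $g\in\cl_L(H)$. By Corollary \ref{cor: localization}, $gH-H$ lies in a finitely generated torsion submodule $Z\subseteq\Q[L/H]_0$. Choose finitely many non-zero generators, none of which is a sum of two non-zero elements of $Z$ with disjoint supports. Translate them so that each support contains the coset $H$, and let $L_1$ be generated by $H$ and the cosets in these supports.

Then $Z$ is induced from a torsion submodule of $\Q[L_1/H]_0$, and in particular $g\in L_1$. By Lemma \ref{lem: induced} and the choice of generators, their supports lie in $\cl_{L_1}(H)$. So $H$ is dense in $L_1$, which implies that $L_1\leq\cl_L(H)$.

Thus $\cl_L(H)$ is a union of finitely generated subgroups in which $H$ is dense. So $H$ is dense in it, and it is finitely generated by Lemma \ref{lem: finitely many}.
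\end{proof}

\section{Affine actions}\label{sec: affine}

Call a finitely generated subgroup of $G$ \emph{good} if it is virtually compact special. By Theorem \ref{thm: lqc}, every finitely generated subgroup is hyperbolic and locally quasiconvex. We use the following results of Groves and Manning \cite[Theorems A and D]{GM23}.

\begin{theorem}\label{thm: GM}
Let a hyperbolic group $P$ act cocompactly on a CAT(0) cube complex, with quasiconvex hyperplane stabilizers. Then the cell stabilizers are quasiconvex. If they are virtually compact special, then so is $P$.
\end{theorem}

\begin{definition}
A $\Q L$-module $N$ is \emph{tame} if every finitely generated $P\leq L$ satisfies the following two conditions.
\begin{enumerate}[(T1)]
\item If $P$ fixes a non-zero vector of $N$, then $P$ is good.
\item Suppose that $P$ acts affinely on $N$, with the given linear part, and that each finitely generated subgroup of $P$ with a fixed point is good. Then $P$ is good.
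\end{enumerate}
\end{definition}

\begin{lemma}\label{lem: tame}
\begin{enumerate}[(i)]
\item Extensions and direct limits of tame modules are tame.
\item If $N$ and $N/N'$ are tame, then so is $N'$.
\item Let $L'\leq L$ be a subgroup of finite index or the kernel of a homomorphism to $\Z$. A $\Q L$-module that is tame over $L'$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition (T1) is immediate in (i) and (ii), so consider (T2). An affine action on $N$ descends to $N/N'$, and a subgroup that fixes a point of $N/N'$ acts affinely on a coset of $N'$. This deals with extensions. Since $P$ is finitely presented, an affine action on a direct limit lifts to some stage, and fixed points there map to fixed points in the limit.

For (ii), extend an affine action on $N'$ to $N$. A subgroup that fixes a point of $N$ fixes either a point of $N'$ or a non-zero vector of $N/N'$.

In (iii), the hypothesis of either (T1) or (T2) implies that all finitely generated subgroups of $P\cap L'$ are good. This suffices if $P\cap L'$ has finite index in $P$. Otherwise, by \cite{BS78}, $P$ is an HNN extension whose vertex and edge groups are finitely generated subgroups of $P\cap L'$, and Theorem \ref{thm: GM} applies.
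\end{proof}

\begin{lemma}\label{lem: cubes}
If $M$ is a tame $\Q S$-module and $S\leq L$, then $N=\Ind_S^LM$ is tame. In particular, free modules are tame.
\end{lemma}
\begin{proof}
Write $N=\bigoplus M_i$, where $i\in L/S$. If $P$ fixes a non-zero vector, then a subgroup of finite index fixes each of its components. This gives (T1).

Suppose that $P$ acts as in (T2). The action is coordinatewise, so $P$ permutes the pairs $(i,a)$ with $a\in M_i$. It therefore permutes the sets
\[
W_{i,a}=\{g\in P:(g\cdot0)_i=a\}.
\]
The number of pairs $(i,a)$ for which $W_{i,a}$ separates $g$ from $g'$ is twice the number of coordinates in which $g\cdot0$ and $g'\cdot0$ differ.

Let $P$ act geometrically on a simply connected simplicial 2-complex with vertex set $P$. The coboundary of each $W_{i,a}$ is dual to a disjoint union of tracks, and each track separates. An edge lies in boundedly many of these coboundaries. So there are finitely many orbits of tracks, and each track is cocompact under its stabilizer. These stabilizers are finitely generated, hence quasiconvex. By \cite{Sag97}, $P$ acts cocompactly on the dual CAT(0) cube complex. By Theorem \ref{thm: GM}, each cell stabilizer $Q$ is finitely generated, and it suffices to show that $Q$ is good.

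Boundedly many tracks separate any two elements of $Q$. So the points of the orbit $Q\cdot0$ have boundedly many non-zero coordinates. Identify $x\in N$ with the indicator function $f_x$ of the set of pairs $(i,x_i)$. Then $Q$ has a bounded orbit in the affine Hilbert space $f_0+\ell^2$, so it fixes a point $f$.

Let $I$ be the set of those $i$ for which there is not a unique $a$ with $f(i,a)>1/2$. For $i\notin I$, let $a_i$ be that unique element. The set $I$ is finite and $Q$-invariant, and almost all $a_i$ vanish. The subgroup $Q'$ that fixes $I$ pointwise has finite index in $Q$, and it preserves
\[
\{x\in N: x_i=a_i\text{ for all }i\notin I\}.
\]
This is an affine space over the tame $\Q Q'$-module $\bigoplus_{i\in I}M_i$. So $Q'$ is good, and hence so is $Q$.
\end{proof}

Call a module \emph{very tame} if it is acyclic and all its acyclic quotients are tame. By Lemmas \ref{lem: Tor2} and \ref{lem: tame}, this class is closed under acyclic submodules, acyclic quotients, extensions and directed unions.

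A non-singular matrix $A$ over $\Q H$ is \emph{very tame over $H$} if $\Ind_H^L\coker A$ is very tame whenever $H\leq L\leq G$. Let $\cR_H\subseteq D_H$ be the set of elements $uA^{-1}v$, where $A$ is very tame over $H$ and $u,v$ have entries in $\Q H$. A block triangular matrix with very tame diagonal blocks is very tame, so $\cR_H$ is a ring containing $\Q H$. These rings increase with $H$ and are compatible with conjugation.

The image of the map $\coker A\to D_H/\Q H$ given by $u\mapsto uA^{-1}v$ is acyclic, by Corollary \ref{cor: localization}. Since $\cR_H/\Q H$ is a sum of such images,
\begin{equation}\label{eq: R}
\cR_H/\Q H\text{ is very tame.}
\end{equation}
Our aim is to prove that $\cR_G=D$. The next lemma is the inductive step.

\begin{lemma}\label{lem: step}
Let $L$ be finitely generated and let $\phi\colon L\twoheadrightarrow\Z$. If a square matrix $A$ over $\Q L$ is invertible over both $\cR_K((t))$ and $\cR_K((t^{-1}))$, then $N=\coker A$ is very tame.
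\end{lemma}
\begin{proof}
Send a row $f$ over $\Q L$ to the coefficients of the negative powers of $t$ in the expansion of $fA^{-1}$ in $\cR_K((t))$, taken modulo $\Q K$. This defines a $\Q K$-linear map from $N$ to a direct sum of copies of $\cR_K/\Q K$. For a large constant $c$, its kernel $Z^+$ satisfies
\[
N_{\geq c}\subseteq Z^+\subseteq N_{\geq-c}.
\]
Truncating $A^{-1}$ shows that $N/N_{\geq c}$ is torsion over $\Q K$. So $N/Z^+$ is a torsion submodule of a very tame module, by (\ref{eq: R}), and is very tame.

Symmetrically, there is a submodule $Z^-$ with $N_{\leq-c}\subseteq Z^-\subseteq N_{\leq c}$ and $N/Z^-$ very tame. Put $Z=Z^+\cap t^{2c}Z^-$. Since $Z^++t^{2c}Z^-=N$, the $\Q K$-module $N/Z$ is very tame. By (\ref{eq: window}), $Z$ lies in a finitely generated $\Q K$-submodule.

Let $T$ be an acyclic quotient of $N$. We must show that $T$ is tame. By Corollary \ref{cor: localization} it is a direct limit of finitely presented acyclic quotients, so we may assume that it is finitely presented. For $i=0,1$, the $D_K[t^{\pm1}]$-module $\Tor_i^{\Q K}(D_K,T)$ is then finitely generated and torsion. So it is finite-dimensional over $D_K$.

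Choose a finitely generated free $\Q K$-submodule $F\subseteq T$ whose basis is a basis of $D_K\otimes_{\Q K}T$. By Corollary \ref{cor: localization}, $T$ is the directed union of the finitely generated submodules $M\supseteq F$ with $M/F$ torsion. Each inclusion $M\to T$ is an isomorphism on $\Tor_0$. Take $M$ so large that it contains the image of $Z$ and the inclusion is onto on $\Tor_1$. Then $T/M$ is an acyclic quotient of $N/Z$, so it is tame over $K$.

We claim that $M$ is induced from a finitely generated subgroup of $K$. By Lemma \ref{lem: Tor2}, $\Tor_1^{\Q K}(D_K,M)$ is finite-dimensional, so the module of relations among finitely many generators of $M$ has finite rank. Finitely many relations span it over $D_K$. Hence $M$ is the quotient of a finitely presented module by a torsion submodule. A finitely presented module is induced from a finitely generated subgroup $K_0$. By Lemmas \ref{lem: induced} and \ref{lem: closure}, $M$ is induced from the finitely generated group $K_1=\cl_K(K_0)$.

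Now let $P\leq K$ be finitely generated. Since $P$ and $K_1$ are quasiconvex and $L$ is torsion-free, there are only finitely many double cosets $PgK_1\subseteq L$ with $P\cap gK_1g^{-1}\neq1$ \cite{GMRS98}. The map $\phi$ is constant on each of them. So, for large $j$, Mackey's formula shows that $t^jM$ is a free $\Q P$-module. As $T/t^jM$ is tame, $T$ is tame over $P$. Hence $T$ is tame over $K$, and so over $L$ by Lemma \ref{lem: tame}(iii).
\end{proof}

\begin{theorem}\label{thm: R is D}
For every $H\leq G$ we have $\cR_H=D_H$.
\end{theorem}
\begin{proof}
We show that $E^{-1}\in\cR_H$ for each expression $E$ over $H$ with non-zero value, by induction on $\|E\|$ for all $H$ at once. We may assume that $H$ is the source and is non-trivial. Linearize $E^{-1}$ as $uA^{-1}v$. It suffices to show that $N_L=\Ind_H^L\coker A$ is very tame for all $L\geq H$. Call $L$ \emph{bad} if it is not.

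First, if $L$ is bad then so is $S=\cl_L(H)$. Indeed, by Lemma \ref{lem: induced}, each acyclic quotient of $N_L$ is induced from an acyclic quotient of $N_S$, and Lemma \ref{lem: cubes} applies.

Second, if $L$ is bad then so is any subgroup $L'$ of index two that contains $H$. Indeed, over $L'$ the module $N_L$ is the sum of $N_{L'}$ and a conjugate of it. Restriction to $L'$ preserves acyclicity, because $D_L=D_{L'}\otimes_{\Q L'}\Q L$. So Lemma \ref{lem: tame}(iii) applies.

Suppose that there is a bad subgroup. By the first observation and Lemmas \ref{lem: finitely many} and \ref{lem: closure}, we can choose $L$ minimal among the finitely generated bad subgroups in which $H$ is dense. Let $\phi\colon L\twoheadrightarrow\Z$. If $\phi(H)=0$, then the closure of $H$ in $\phi^{-1}(2\Z)$ contradicts minimality.

So $\phi(H)\neq0$, and $E$ is not homogeneous. Consider the expansions of $E$ and of the expressions inverted inside it, in powers of $t$ or of $t^{-1}$. By Lemma \ref{lem: Hughes}, every coefficient has complexity less than $\|E\|$. By induction, the non-zero coefficients are units of $\cR_K$. So $E^{-1}$ can be evaluated in $\cR_K((t))$ and in $\cR_K((t^{-1}))$, and $A$ is invertible over both. By Lemma \ref{lem: step}, $L$ is not bad, a contradiction.
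\end{proof}

The main theorem now follows quickly.

\begin{proof}[Proof of Theorem \ref{thm: main}]
The augmentation ideal $I\subseteq\Q G$ is finitely generated, and is independent by Corollary \ref{cor: b2}. Elements of $I$ that form a basis of $D\otimes_{\Q G}I$ generate a free submodule $F$, and $I/F$ is acyclic. So $I/F$ is an acyclic quotient of $\coker A$, for some non-singular $n\times n$ matrix $A$.

The map $f\mapsto fA^{-1}$ embeds $\coker A$ in $(D/\Q G)^n$, which is very tame by (\ref{eq: R}) and Theorem \ref{thm: R is D}. Hence $I/F$ is tame, and so is $I$. The action of $G$ on the affine space $1+I$ is free, because $G$ is torsion-free. By (T2), $G$ is virtually compact special.

By Theorem \ref{thm: lqc}, $G$ is hyperbolic and locally quasiconvex. A hyperbolic, virtually compact special group is linear over $\Z$ and has separable quasiconvex subgroups \cite{HW08}. If it also has cohomological dimension at most two and $b_2^{(2)}=0$, then it is virtually free-by-cyclic \cite[Theorem 1.1]{KL24}.
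\end{proof}

\section{Stackings and other curvature conditions}\label{sec: stackings}

Louder and Wilton conjectured that every group with a good branched stacking is hyperbolic and has a virtual quasiconvex hierarchy \cite[\S5]{LW20}. One motivation was to produce an \emph{unwrapped cover}, that is, a finite cover of the orbicomplex which is a genuine 2-complex. Theorem \ref{thm: main} shows that the existence of this cover is all that is missing.

\begin{corollary}
Let $G$ be the fundamental group of a compact orbicomplex with a good branched stacking. If the orbicomplex has an unwrapped cover $X$, then $G$ is hyperbolic and virtually compact special, and so has a virtual quasiconvex hierarchy.
\end{corollary}
\begin{proof}
Let $Y\to X$ be as in Definition \ref{defn: NBI}, and pull the stacking back to $Y$. By \cite{LW17}, $-\chi(Y^{(1)})$ is the number of open arcs in the top of this stacking. Every edge of $Y$ has at least two sides, so the top and the bottom are disjoint. Hence a circle that covers an attaching circle of the orbicomplex with degree $d$ contains at least $d$ of these arcs. All cone points have order at least two, so $-\chi(Y^{(1)})\geq2\Area(Y)$. Thus $X$ has negative branched immersions.
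\end{proof}

We do not know how to construct unwrapped covers in general. Nor have we treated Wise's negative immersions, which constrain only unbranched immersions, or the condition of negative irreducible curvature from \cite{Wil24}. However, Sections \ref{sec: torsion}--\ref{sec: affine} use curvature only through local indicability, asphericity, Theorem \ref{thm: lqc}, Corollary \ref{cor: b2} and Lemma \ref{lem: finitely many}. They therefore prove the following criterion.

\begin{theorem}
Let $G$ be the fundamental group of a compact aspherical 2-complex. Suppose that $G$ is locally indicable, hyperbolic and locally quasiconvex, that $b_2^{(2)}(G)=0$, and that each finitely generated subgroup is dense in only finitely many finitely generated subgroups. Then $G$ is virtually compact special and virtually free-by-cyclic.
\end{theorem}

We expect that the hypotheses on dimension, $L^2$-homology and density can all be dropped.

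\begin{conjecture}
Every locally indicable, locally quasiconvex hyperbolic group is virtually compact special.
\end{conjecture}

\begin{thebibliography}{GMRS98}

\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013).

\bibitem[BS78]{BS78} R.~Bieri and R.~Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. \textbf{53} (1978).

\bibitem[Coh06]{Coh06} P.~M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[DHS04]{DHS04} W.~Dicks, D.~Herbera and J.~S\'anchez, \emph{On a theorem of Ian Hughes about division rings of fractions}, Comm. Algebra \textbf{32} (2004).

\bibitem[FLS26]{FLS26} S.~P. Fisher, M.~Linton and P.~S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

\bibitem[Gab02]{Gab02} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002).

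\bibitem[GMRS98]{GMRS98} R.~Gitik, M.~Mitra, E.~Rips and M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. \textbf{350} (1998).

\bibitem[Gr\"a20]{Gra20} J.~Gr\"ater, \emph{Free division rings of fractions of crossed products of groups with Conradian left-orders}, Forum Math. \textbf{32} (2020).

\bibitem[GM23]{GM23} D.~Groves and J.~F. Manning, \emph{Hyperbolic groups acting improperly}, Geom. Topol. \textbf{27} (2023).

\bibitem[HW08]{HW08} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem[Hug70]{Hug70} I.~Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. \textbf{23} (1970).

\bibitem[Jai24]{Jai24} A.~Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, preprint, 2024.

\bibitem[JL25]{JL25} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. \textbf{201} (2025).

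\bibitem[JLA20]{JLA20} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020).

\bibitem[Kap01]{Kap01} I.~Kapovich, \emph{The combination theorem and quasiconvexity}, Internat. J. Algebra Comput. \textbf{11} (2001).

\bibitem[KK21]{KK21} D.~Kielak and P.~Kropholler, \emph{Isoperimetric inequalities for Poincar\'e duality groups}, Proc. Amer. Math. Soc. \textbf{149} (2021).

\bibitem[KL24]{KL24} D.~Kielak and M.~Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[Lin]{Lin} M.~Linton, \emph{One-relator hierarchies}, Duke Math. J.

\bibitem[LW17]{LW17} L.~Louder and H.~Wilton, \emph{Stackings and the $W$-cycles conjecture}, Canad. Math. Bull. \textbf{60} (2017).

\bibitem[LW20]{LW20} L.~Louder and H.~Wilton, \emph{One-relator groups with torsion are coherent}, Math. Res. Lett. \textbf{27} (2020).

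\bibitem[LW24]{LW24} L.~Louder and H.~Wilton, \emph{Uniform negative immersions and the coherence of one-relator groups}, Invent. Math. \textbf{236} (2024).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Virtual compact specialness of hyperbolic one-relator groups}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Sag97]{Sag97} M.~Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra \textbf{189} (1997).

\bibitem[Sch85]{Sch85} A.~H. Schofield, \emph{Representations of rings over skew fields}, Cambridge University Press, 1985.

\bibitem[Wil24]{Wil24} H.~Wilton, \emph{Rationality theorems for curvature invariants of 2-complexes}, J. Reine Angew. Math. (2024).

\bibitem[Wis04]{Wis04} D.~T. Wise, \emph{Sectional curvature, compact cores, and local quasiconvexity}, Geom. Funct. Anal. \textbf{14} (2004).

\bibitem[Wis21]{Wis21} D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

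\bibitem[Wis22]{Wis22} D.~T. Wise, \emph{Coherence, local indicability and nonpositive immersions}, J. Inst. Math. Jussieu \textbf{21} (2022).

\end{thebibliography}

\end{document}
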